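# Contracted confidence ellipsoids for a normal mean

Claude

*Autonomous unpublished manuscript*

**Abstract.** We contract the usual confidence ellipsoids for a normal mean in dimension $d\ge3$, and link the contractions across levels by adapting the composite similarity mapping of Tsao and Wu [*Ann. Statist.* **41** (2013) 2176–2196], which gives each contour of a likelihood ratio its own similarity transformation. The resulting ellipsoids are explicit, nested, of the usual shape and strictly smaller for every sample. They have strictly greater coverage at every parameter value and every confidence level. The covariance matrix may be known or, as for Hotelling's ellipsoid, completely unknown. We then determine how far the contraction can go. At any fixed level above one half, a radius of the type proposed by Stein, slightly enlarged, keeps the exact coverage above the nominal level in all sufficiently large dimensions. With known covariance, its volume is optimal to second order among regions of any shape. It follows that the empirical Bayes ball of Casella and Hwang, supported since 1983 by numerical evidence, dominates the usual ball in all sufficiently large dimensions.

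## 1. Introduction

Stein (1962) argued that the usual confidence ball for a high-dimensional normal mean is much larger than it needs to be. Brown (1966) and Joshi (1967) proved that it is inadmissible for $d\ge3$, and Joshi (1969) proved that it is admissible for $d\le2$. Hwang and Casella (1982, 1984) raised its coverage by moving its centre to a positive-part James–Stein estimator. Recentring alone, however, leaves the user with the same radius and the same guaranteed level. One would like a recentred ball whose radius is also smaller, and whose coverage is proved never to fall below the nominal level. We call the task of finding such a ball, and its smallest possible size, the *radius problem*.

To see the difficulty, let the mean move away from the point towards which we shrink. The gain from recentring and the loss from reducing the radius then both tend to zero. Validity depends on the sign of their difference, which a limit theorem for the coverage probability does not determine.

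Casella and Hwang (1983) proposed an empirical Bayes radius and found numerically that it is valid when $d$ is large enough. The regions of Berger (1980), Samworth (2005) and Abeysekera and Kabaila (2017) also rely on numerical checks of coverage. Faith (1976), Shinozaki (1989) and Tseng and Brown (1997) obtained smaller volumes analytically or partly analytically, but their regions are not balls. The balls of Stein (1981) and Beran (1995) are valid asymptotically. Those of Baraud (2004) and Cai and Low (2006) have nonasymptotic coverage, but are not guaranteed to be smaller than the usual ball. Efron (2006) studied minimum volume regions, and Casella and Hwang (2012) survey the subject. For a completely unknown covariance matrix, invariant regions were studied by Hooper (1982). We know of no published proof that a smaller copy of Hotelling's ellipsoid can keep its coverage.

In this paper we address the radius problem, and link our regions across levels through the contour-by-contour construction of Tsao and Wu (2013). They expanded empirical likelihood contours to gain coverage, whereas we move and contract likelihood ratio contours to save volume. We obtain an explicit solution for every $d\ge3$, valid at all levels at once, with known or unknown covariance. We then find the smallest valid radius to second order in large dimensions, and deduce the claim of Casella and Hwang.

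Throughout, $\theta_0$ is the true mean and $|\cdot|$ is the Euclidean norm. We shrink towards the origin, which may be replaced by any fixed point.

## 2. Preliminaries

We first describe the two models and the mapping that we will adapt.

### 2.1. The usual confidence ellipsoids

Let $X\sim N_d(\theta_0,\Sigma)$, where $d\ge3$ and $\Sigma$ is positive definite. We work under either of the following assumptions.

$(A_1)$ $\Sigma$ is known, and $V=\Sigma$.

$(A_2)$ $\Sigma$ is unknown, and $V=S/(\nu+4)$. Here $\nu\ge1$, and $S$ is a Wishart matrix, independent of $X$, with scale $\Sigma$ and $\nu+d-1$ degrees of freedom.

A normal sample of size $n>d$ leads to $(A_2)$ with $\nu=n-d$. The divisor $\nu+4$ is only a convenient normalization. Write
$$
\langle x,y\rangle=x^TV^{-1}y,\qquad \|x\|^2=\langle x,x\rangle,\qquad l(\theta)=\|X-\theta\|^2 .
$$
Then $l(\theta_0)$ is distributed as $\chi^2_d$ under $(A_1)$, and as $(\nu+4)\chi^2_d/\chi^2_\nu$, with independent numerator and denominator, under $(A_2)$. The usual region is
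$$
\mathcal C_\tau=\{\theta:l(\theta)\le\tau\},
$$
where $\tau$ is a quantile of this distribution. Under $(A_2)$ it is Hotelling's ellipsoid. To treat the models together, put
$$
u=0\ \text{ under }(A_1),\qquad u=\frac{\tau}{\tau+\nu+4}\ \text{ under }(A_2).
$$

### 2.2. Composite similarity mappings

Let $l$ be, for the moment, an empirical log-likelihood ratio with minimum at $\tilde\theta$. Tsao and Wu (2013) defined
$$
h(\theta)=\tilde\theta+\Big\{1+\frac{l(\theta)}{2n}\Big\}(\theta-\tilde\theta),\qquad l^*=l\circ h^{-1}.
$$
On each contour of $l$, the mapping $h$ is a similarity. Thus $l^*$ has contours of the original shape, and their size can be chosen separately at each level.

We make two changes. Our similarity ratios are less than one, and the centre of the image also varies with the contour.

## 3. Contracted confidence ellipsoids

### 3.1. The mapping of the contours

For $\tau>0$, let
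$$
A(\tau)=\min\Big\{\frac34,\frac{d-2}{\tau+d}\Big\},\qquad \beta(\tau)=\frac{A(\tau)\,\tau}{\|X\|^2+\tau}. \tag{3.1}
$$
Define $h(X)=X$ and, for $\theta\ne X$,
$$
h(\theta)=\{1-\beta(\tau)\}X+\sqrt{1-\beta(\tau)^2}\,(\theta-X),\qquad \tau=l(\theta). \tag{3.2}
$$
The next theorem describes the geometry of $h$. All proofs are in the Appendix.

**Theorem 3.1.** *Under $(A_1)$ or $(A_2)$:*

(i) *$h$ is a similarity with ratio less than one on each contour $\{l=\tau\}$, $\tau>0$;*

(ii) *$h$ is a bijection of $\mathbb R^d$;*

(iii) *the function $l^*=l\circ h^{-1}$ has sublevel sets*
$$
\mathcal C^*_\tau=\{l^*\le\tau\}=\big\{\theta:\|\theta-\{1-\beta(\tau)\}X\|^2\le\tau\{1-\beta(\tau)^2\}\big\}. \tag{3.3}
$$

The regions (3.3) are therefore nested, and each is a smaller copy of $\mathcal C_\tau$. They are equivariant under nonsingular linear transformations. Their centres have the form used by Brown (1966) and Joshi (1967), with explicit constants that depend on the contour.

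### 3.2. Coverage under the mapping

Coverage depends on three inner products. The first lemma, a standard multivariate calculation, expresses them through a single spherical vector.

**Lemma 3.1.** *Fix $\tau>0$. There are independent $\lambda\ge0$ and $z\in\mathbb R^d$ such that, with $Z=|z|^2$, $r=Z-z_1^2$ and $W=(1-uZ)/(1-u)$,*
$$
l(\theta_0)=\frac{\tau Z}{W},\qquad \langle\theta_0,X-\theta_0\rangle=\frac{\tau\lambda z_1}{W},\qquad \|\theta_0\|^2=\frac{\tau\lambda^2(1-ur)}{W}. \tag{3.4}
$$
*The density of $z$ is proportional to $e^{-\tau Z/2}$ under $(A_1)$, and to $W^{(\nu-2)/2}$ on $\{W>0\}$ under $(A_2)$.*

Next consider a two-parameter family of regions. For $0<A<B\le1$, let
$$
\mathcal E_\tau(A,B)=\big\{\theta:\|\theta-(1-\beta)X\|^2\le\tau(1-\beta)(1+B\beta)\big\},\qquad \beta=\frac{A\tau}{\|X\|^2+B\tau}. \tag{3.5}
$$
Each of them is smaller than $\mathcal C_\tau$, and $\mathcal C^*_\tau=\mathcal E_\tau(A(\tau),1)$.

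**Lemma 3.2.** *Let $A>0$ and $A+\frac14\le B\le1$. Suppose that*
$$
(d-2)(1-u)\log\frac{2(1+B)}{1+A+B}\ \ge\ \log\frac{1+A}{B}+Q, \tag{3.6}
$$
*where $Q=A\tau/(2B)$ under $(A_1)$ and $Q=\frac{\nu+2}{2}\log\frac{B}{B-Au}$ under $(A_2)$. Then, for all $\theta_0$ and $\Sigma$,*
$$
P\{\theta_0\in\mathcal E_\tau(A,B)\}>P\{\theta_0\in\mathcal C_\tau\}.
$$

As in Hwang and Casella (1982), the proof compares acceptance regions. Its main step pairs each slice of the sample space where coverage is lost with a slice of greater probability where coverage is gained. The choice (3.1) satisfies (3.6) on every contour, which gives our first main result.

**Theorem 3.2.** *Under $(A_1)$ or $(A_2)$, for every $d\ge3$, $\theta_0$ and $\Sigma$,*
$$
P\{l^*(\theta_0)\le\tau\}>P\{l(\theta_0)\le\tau\}\qquad\text{for all }\tau>0 .
$$

The dependence of the mapping on the contour is essential. Under $(A_1)$, Brown and Hwang (1989) proved that no estimator $\delta(X)$ satisfies
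$$
P\{\|\delta(X)-\theta_0\|^2\le\tau\}\ge P\{l(\theta_0)\le\tau\}
$$
for all $\tau$ and $\theta_0$, with strict inequality somewhere. Hence Theorem 3.2 cannot hold for concentric balls that are no larger than the usual ones.

### 3.3. The second order radius

Much more contraction is possible when the level is fixed and $d$ is large. Fix $\alpha\in(0,\frac12)$, and let $\tau$ be the $1-\alpha$ quantile of $l(\theta_0)$. We now use the positive-part James–Stein weights
$$
\beta=\min\Big\{1,\frac{d-2}{\|X\|^2}\Big\},\qquad\gamma=1-\beta .
$$
For real $\varepsilon$, define
$$
R_\varepsilon=\gamma d+(\tau-d)\sqrt{\gamma^2+\beta^2}+\varepsilon\beta\sqrt d,\qquad
\mathcal S_\varepsilon=\{\theta:\|\theta-\gamma X\|^2\le R_\varepsilon\}. \tag{3.7}
$$
The contour $\{l=\tau\}$ is thus mapped with similarity ratio $(R_\varepsilon/\tau)^{1/2}$. Under $(A_1)$, $\mathcal S_0$ is a version of the asymptotic region of Stein (1981) and Beran (1995). The new point is an exact inequality that holds over the whole parameter space.

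**Theorem 3.3.** *Fix $\alpha\in(0,\frac12)$, $\varepsilon>0$ and $K<\infty$. Assume $(A_1)$, or $(A_2)$ with $d\le K\nu$. There is a $d_0=d_0(\alpha,\varepsilon,K)$ such that, for all $d\ge d_0$, we have $R_\varepsilon<\tau$ for every sample, and*
$$
P\{\theta_0\in\mathcal S_\varepsilon\}>1-\alpha\qquad\text{for all }\theta_0\text{ and }\Sigma .
$$

The empirical Bayes ball of Casella and Hwang (1983) has centre $\gamma X$ and squared radius
$$
R_{CH}=M(\tau-d\log M),\qquad M=1-\frac{d-2}{\max\{\|X\|^2,\tau\}} .
$$
For large $d$ it contains $\mathcal S_1$, which gives the following result.

**Corollary 3.1.** *Under $(A_1)$, for each $\alpha\in(0,\frac12)$ and all sufficiently large $d$, the Casella–Hwang ball is smaller than the usual ball for every sample and has coverage greater than $1-\alpha$ at every $\theta_0$.*

The last theorem shows that $\varepsilon$ cannot be negative, even if the shape of the region is unrestricted.

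**Theorem 3.4.** *Assume $(A_1)$. Fix $\alpha\in(0,\frac12)$, $\varepsilon>0$ and $1<n_1<n_2<\infty$. For all sufficiently large $d$, there is no jointly measurable confidence region that has both of the following properties:*

(i) *its coverage is at least $1-\alpha$ at every $\theta_0$;*

(ii) *its volume is at most that of $\mathcal S_{-\varepsilon}$ whenever $n_1\le\|X\|^2/d\le n_2$.*

In the sense of these two theorems, the smallest attainable logarithm of the volume ratio to $\mathcal C_\tau$ is $\frac d2\log(R_0/\tau)+o(\sqrt d)$ on each such range of $\|X\|^2/d$.

## 4. Numerical examples

Table 1 gives volume ratios under $(A_1)$ at $\|X\|^2=d$, a typical value when $\theta_0=0$. The entries are evaluated from (3.3) and (3.5). Each listed value of $A$ satisfies the hypotheses of Lemma 3.2 with $B=3/4$, so every region in the table has coverage above 95% at every mean.

**Table 1.** *Volumes relative to the usual 95% ball*

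| $d$ | 5 | 10 | 20 | 50 | 100 |
|---|---|---|---|---|---|
| $\mathcal C^*_\tau$ | 0.96 | 0.84 | 0.63 | 0.24 | 0.049 |
| $\mathcal E_\tau(A,3/4)$ | 0.87 | 0.60 | 0.25 | 0.016 | 0.0002 |
| Value of $A$ | 0.18 | 0.30 | 0.39 | 0.47 | 0.50 |

The region $\mathcal C_\tau^*$ needs no tuning and serves all levels. When only one level is needed, choosing $A$ and $B$ through (3.6) saves considerably more volume.

## 5. Concluding remarks

Theorem 3.2 solves the existence part of the radius problem in every dimension $d\ge3$, for both the usual ball and Hotelling's ellipsoid. With known covariance, Theorems 3.3 and 3.4 solve its quantitative part to second order.

Some questions remain. Our proofs give no numerical value for the dimension thresholds in Theorem 3.3 and Corollary 3.1, so Lemma 3.2 is the result to use at a specified $d$. Its regions do not attain the bound of Theorem 3.4. We also have no matching lower bound under $(A_2)$.

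## Appendix

We will repeatedly use the identity
$$
\|\theta-(1-\beta)X\|^2=(1-\beta)l(\theta)+\beta\|\theta\|^2-\beta(1-\beta)\|X\|^2. \tag{A.1}
$$
With $D=B-A$, it shows that $\theta\in\mathcal E_\tau(A,B)$ if and only if
$$
l(\theta)+\frac{A\tau\|\theta\|^2}{\|X\|^2+D\tau}\le(1+A)\tau, \tag{A.2}
$$
with equality exactly on the boundary.

**Proof of Theorem 3.1.** Since $0<\beta(\tau)\le3/4$, part (i) follows from (3.2). Moreover, $h$ maps $\{l=\tau\}$ bijectively onto the boundary of $\mathcal E_\tau=\mathcal E_\tau(A(\tau),1)$.

Put $a(\tau)=\tau A(\tau)$. The function $A(\tau)$ is nonincreasing, while $a(\tau)$ and $\tau-a(\tau)$ are increasing. Fix $\theta$ and let
$$
g(\tau)=\frac{\|\theta\|^2}{\|X\|^2+\tau-a(\tau)}-1,\qquad T(\tau)=\tau\{1-A(\tau)g(\tau)\}=\tau-a(\tau)g(\tau).
$$
Then $g$ is nonincreasing. By (A.2), $\theta\in\mathcal E_\tau$ if and only if $l(\theta)\le T(\tau)$.

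If $T(\tau)>0$ and $\tau'>\tau$, then $T(\tau')>T(\tau)$. This follows from the first expression for $T$ when $g(\tau)\ge0$, and from the second when $g(\tau)<0$. Also, $T$ is continuous, $T(\tau)\le2\tau$, and $T(\tau)\ge\tau$ for large $\tau$.

Hence each $\theta\neq X$ lies on the boundary of exactly one $\mathcal E_{\tau_*}$, and it belongs to $\mathcal E_\tau$ exactly when $\tau\ge\tau_*$. For $\theta=X$ we have $g<0$, so $X$ is interior to every $\mathcal E_\tau$. This proves (ii) and (iii). ∎

**Proof of Lemma 3.1.** By linear invariance, take $\Sigma=I$. Put $\Delta=X-\theta_0$. Under $(A_1)$, rotate $\theta_0$ onto the positive first axis and take $z=\Delta/\sqrt\tau$ and $\lambda=|\theta_0|/\sqrt\tau$.

Under $(A_2)$, let $T=S+\Delta\Delta^T$ and $w=T^{-1/2}\Delta$. The density of $(\Delta,S)$ is proportional to $(\det S)^{(\nu-2)/2}e^{-\operatorname{tr}T/2}$. We have $\det S=(1-|w|^2)\det T$, and the change of variables to $(w,T)$ has Jacobian $(\det T)^{1/2}$. Thus $w$ is independent of $T$ and has density proportional to $(1-|w|^2)^{(\nu-2)/2}$ on the unit ball.

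Put $z=w/\sqrt u$, and write $x'=T^{-1/2}x/\sqrt u$ for any vector $x$. Inverting $S=T^{1/2}(I-ww^T)T^{1/2}$ and using $(\nu+4)u=\tau(1-u)$ gives
$$
\langle x,y\rangle=\frac{\tau}{W}\big\{(1-uZ)\,x'\cdot y'+u(z\cdot x')(z\cdot y')\big\}.
$$
Here $\Delta'=z$, and $\theta_0'$ depends only on $T$. Given $T$, rotate $\theta_0'$ to $(\lambda,0,\dots,0)$. This preserves the conditional law of $z$ and yields (3.4). ∎

**Proof of Lemma 3.2.** We condition on $\lambda$. Put
$$
D=B-A\in[\tfrac14,1),\qquad m=\frac{1+D}{2}<1,\qquad b=Au .
$$
Index the contours by $j$, where $l(\theta_0)=\tau(1+Aj)$. By (3.4),
$$
W=\frac1{1+bj},\qquad Z=\frac{1+Aj}{1+bj}.
$$
The usual region covers $\theta_0$ when $j\le0$. By (A.2), the new region covers it when
$$
\|\theta_0\|^2\le(1-j)(\|X\|^2+D\tau). \tag{A.3}
$$
Apart from a null set, this requires $j<1$. With $\zeta=j/(1-j)$, (3.4) then turns (A.3) into
$$
F(\lambda):=2\lambda z_1+Z+DW-\lambda^2(1-ur)\zeta\ge0. \tag{A.4}
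$$
Call $z$ *lost* if $j<0$ and (A.4) fails, and *gained* if $0<j<1$ and (A.4) holds. We must show that the gained set has the greater probability.

*Step 1: the depth of a lost point.* Let $z$ be lost and put $y=-j$. By (A.3) and the triangle inequality,
$$
(1+y)D\tau<\|\theta_0\|^2-(1+y)\big(\|\theta_0\|-\sqrt{l(\theta_0)}\big)^2\le\frac{1+y}{y}\,l(\theta_0).
$$
The last inequality follows by maximizing over $\|\theta_0\|$. Hence $Dy<1-Ay$, that is,
$$
y<1/B. \tag{A.5}
$$

*Step 2: reduction to $\lambda\ge1$.* Let $0\le\lambda<1$, and suppose that $F(1)\ge0>F(\lambda)$ at a point with $j<1$. We have
$$
F(\lambda)=\lambda F(1)+(1-\lambda)\{Z+DW+\lambda(1-ur)\zeta\},
$$
so the expression in braces is negative. This forces $j<0$, so the point is lost and (A.5) applies. Since $W\ge1$,
$$
Z+DW\ge1-Ay+D>\frac{D(1+B)}{B}\ge\frac{1+B}{4B}\ge\frac1{1+B}>|\zeta| .
$$
The expression in braces is then positive, a contradiction. Coverage at any $\lambda<1$ is therefore at least coverage at $\lambda=1$. From now on, $\lambda\ge1$.

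*Step 3: slicing the two sets.* Put $x=2\lambda z_1+Z+D$. By Lemma 3.1, the density of $(x,j)$ is proportional to $r^{(d-3)/2}q(j)$ on $\{r>0\}$, where
$$
r=Z-\frac{(x-Z-D)^2}{4\lambda^2},\qquad
q(j)=\begin{cases}e^{-A\tau j/2}&\text{under }(A_1),\\ (1+bj)^{-(\nu+2)/2}&\text{under }(A_2).\end{cases}
$$
The function $q$ is decreasing and log-convex on $[-1/B,\infty)$. Let
$$
r_0(x)=1-\frac{(x-2m)^2}{4\lambda^2}
$$
be the value of $r$ at $j=0$. Then
$$
4\lambda^2\{r-r_0(x)\}=(Z-1)(4\lambda^2+2x-Z-1-2D).
$$
If $x>0$ and $0<j<1$, the last factor is positive, because $Z+1+2D\le2+A+2D\le4$. At a sample point with $j<0$ we have $Z<1$, and the last factor equals
$$
4\lambda^2+4\lambda z_1+Z-1\ge(2\lambda-\sqrt Z)^2-1\ge0 .
$$
Thus $r\ge r_0(x)$ in the first case, and $r\le r_0(x)$ in the second.

Since $1-W=bj/(1+bj)\le b\zeta$, condition (A.4) holds whenever
$$
\{\lambda^2(1-ur)+Db\}\zeta\le x .
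$$
Define $H(x)=\lambda^2\{1-ur_0(x)\}+Db>0$. The comparisons of $r$ with $r_0$ give two conclusions.

(a) If $x>0$ and $r_0(x)>0$, then every point with $0<j<J(x):=x/\{x+H(x)\}$ is gained.

(b) Every lost point with $r>0$ has $x<0$, $r_0(x)>0$ and $-j\le y(x)$. Here $y(x)$ is the largest $y\in(0,1/B]$ satisfying
$$
\frac{y}{1+y}\le\frac{|x|}{H(x)}. \tag{A.6}
$$

Up to a common positive constant, we therefore have
$$
\begin{aligned}
P(\text{gained})&\ge\int_{x>0,\ r_0(x)>0}r_0(x)^{(d-3)/2}\int_0^{J(x)}q(j)\,dj\,dx,\\
P(\text{lost})&\le\int_{x<0,\ r_0(x)>0}r_0(x)^{(d-3)/2}\int_{-y(x)}^0q(j)\,dj\,dx .
\end{aligned} \tag{A.7}
$$

*Step 4: pairing the slices.* Let $\Pi=(\lambda^2-m^2)/m>0$, so that
$$
4\lambda^2r_0(x)=4m(\Pi+x)-x^2 .
$$
If $x<0$ and $r_0(x)>0$, then $\Pi+x>0$. For such $x$, define
$$
\Lambda=\frac{\Pi}{\Pi+x}>1,\qquad x'=\Lambda|x|=\Pi(\Lambda-1).
$$
Then $\Pi+x'=\Lambda^2(\Pi+x)$, which gives
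$$
r_0(x')=\Lambda^2r_0(x),\qquad \frac{dx'}{dx}=-\Lambda^2 .
$$
By (A.7), it suffices to prove that, with $y=y(x)$,
$$
\Lambda^{d-1}\int_0^{J(x')}q>\int_{-y}^0q . \tag{A.8}
$$

We have $H(x')=\Lambda^2H(x)-(\Lambda^2-1)(\lambda^2+Db)$. Using (A.6) and $\lambda^2/\Pi\ge m$, we find
$$
\frac1{J(x')}=1+\frac{\Lambda H(x)}{|x|}-(\Lambda+1)\frac{\lambda^2+Db}{\Pi}
\le\frac\Lambda y+(\Lambda+1)(1-m)<\frac{\Lambda\{1+(1-D)y\}}{y}.
$$
Since $q$ is decreasing, and $q(j-y)\le q(-y)q(j)$ for $j\ge0$ by log-convexity,
$$
\int_0^{J(x')}q>\frac{\int_0^yq}{\Lambda\{1+(1-D)y\}}\ge\frac{\int_{-y}^0q}{\Lambda\{1+(1-D)y\}\,q(-y)} .
$$
Hence (A.8) will follow from
$$
(d-2)\log\Lambda\ge G_2(y):=\log\{1+(1-D)y\}+\log q(-y). \tag{A.9}
$$

*Step 5: proof of (A.9).* We have $m|x|\le\lambda^2(1-1/\Lambda)$ and $r_0(x)=r_0(x')/\Lambda^2\le1/\Lambda$. By (A.6),
$$
p:=\frac{my}{1+y}\le\frac{\Lambda-1}{\Lambda-u}.
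$$
Thus $\Lambda\ge(1-up)/(1-p)\ge(1-p)^{u-1}$, by Bernoulli's inequality. In other words,
$$
\log\Lambda\ge(1-u)G_1(y),\qquad G_1(y)=\log\frac{1+y}{1+(1-m)y}.
$$
The ratio
$$
\frac{G_2'(y)}{G_1'(y)}=\frac{(1+y)\{1+(1-m)y\}}{m}\Big[\frac{1-D}{1+(1-D)y}+\frac{d}{dy}\log q(-y)\Big]
$$
is increasing. So the derivative of $(d-2)(1-u)G_1-G_2$ can change sign only from positive to negative. This function vanishes at $0$, and (3.6) says that it is nonnegative at $1/B$. It is therefore nonnegative on $[0,1/B]$, which proves (A.9). ∎

**Proof of Theorem 3.2.** We verify (3.6) for $B=1$ and $A=A(\tau)\le3/4$. By (3.1),
$$
A(\tau+2)\le(d-2)(1-A).
$$
Put $w=\sqrt{1-A}$, and divide both sides of (3.6) by $1-u$.

Under $(A_1)$, the right side is at most $A+A\tau/2\le A(\tau+2)/(2w)$. Under $(A_2)$, we use
$$
-\log(1-Au)\le-u\log(1-A)\le\frac{uA}{w},\qquad\frac{u}{1-u}=\frac{\tau}{\nu+4}.
$$
These bound the right side by
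$$
A+\frac{A\tau}{\nu+4}+\frac{(\nu+2)A\tau}{2(\nu+4)w}\le\frac{A(\tau+2)}{2w}.
$$
In both cases, the right side is at most $(d-2)w/2$. The left side is at least $(d-2)(\log2-A/2)$, and
$$
\log2-\frac A2-\frac w2=\log2-\frac12+\frac{w^2-w}{2}\ge\log2-\frac58>0 .
$$
Lemma 3.2 and Theorem 3.1(iii) complete the proof. ∎

**Proof of Theorem 3.3.** Write
$$
l=l(\theta_0),\qquad \xi=\langle\theta_0,X-\theta_0\rangle,\qquad\sigma=\sqrt{\gamma^2+\beta^2},\qquad s^2=\frac{2d}{1-u},
$$
and let $c_\alpha=\Phi^{-1}(1-\alpha)>0$. Along any permitted sequence with $d\to\infty$, the chi-square representation of $l$ shows that $u$ stays bounded away from one and that
$$
(l-d)/s\Rightarrow N(0,1),\qquad(\tau-d)/s\to c_\alpha . \tag{A.10}
$$
For large $d$ we thus have $\tau>d$, and $R_\varepsilon\le\tau-\beta(d-\varepsilon\sqrt d)<\tau$.

Since $\beta\|X\|^2\le d$,
$$
\|\gamma X-\theta_0\|^2=(1-2\beta)l-2\beta\xi+\beta^2\|X\|^2\le\gamma d+(1-2\beta)(l-d)-2\beta\xi .
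$$
Hence $\theta_0$ is covered whenever
$$
(1-2\beta)(l-d)-2\beta\xi\le(\tau-d)\sigma+\varepsilon\beta\sqrt d. \tag{A.11}
$$

We show that, for large $d$, the coverage conditional on $\lambda$ exceeds $1-\alpha$ for every $\lambda$. Otherwise this fails along a sequence with $d\to\infty$. Passing to a subsequence, we may suppose that $u$ converges and that $\lambda$ converges in $[0,\infty]$.

Let $\omega=z_1/\sqrt Z$. It is symmetric and independent of $l$. Moreover $\sqrt d\,\omega\Rightarrow N(0,1)$, and the even moments of $\sqrt d\,\omega$ are at most those of $N(0,1)$.

*Case 1: $\lambda$ has a finite limit.* Let $t=\lim(1-u)\lambda^2$. By (3.4), $\|X\|^2/d\to1+t$ in probability, so $\beta\to\beta_0=1/(1+t)>0$. Also, $(l-d)/s$ and $\xi/s$ converge jointly to independent centred normal variables with variances $1$ and $t/2$.

The left side of (A.11), divided by $s$, is therefore asymptotically centred normal with variance
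$$
(1-2\beta_0)^2+2\beta_0^2t=\beta_0^2+(1-\beta_0)^2=:\sigma_0^2 .
$$
The right side, divided by $s$, tends in probability to a constant greater than $c_\alpha\sigma_0$. The probability of (A.11) thus has a limit greater than $1-\alpha$, a contradiction.

*Case 2: $\lambda\to\infty$.* Put
$$
k=\frac l\tau-1,\qquad a=\frac{d-2}{\tau},\qquad\eta=\frac{\tau-d+\varepsilon\sqrt d}{\tau}.
$$
Then $a\to1$ and $\eta\asymp d^{-1/2}$, while $W=1/(1+uk)$ and $Z=(1+k)W$. Since $\sigma\ge1-\beta$, condition (A.11) follows from
$$
(1-2\beta)(l-\tau)\le\beta(2\xi+\tau\eta). \tag{A.12}
$$
Consider
$$
\psi(k)=\frac{a(2\lambda\sqrt Z\,\omega+W\eta)}{\lambda^2\{1-uZ(1-\omega^2)\}+2\lambda\sqrt Z\,\omega+Z-2aW}.
$$
By (3.4), the denominator equals $W\{\|X\|^2-2(d-2)\}/\tau$. Since $1-uZ=(1-u)W$, it is positive and of exact order $\lambda^2$, uniformly in $-1<k\le1$ and $|\omega|\le1$. On this range we therefore have $\beta=(d-2)/\|X\|^2$, and (A.12) is equivalent to $k\le\psi(k)$.

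Let $\rho=|\omega|/\lambda+\eta/\lambda^2$, which tends to zero uniformly in $\omega$. Each of $Z-1$, $\sqrt Z-1$ and $W-1$ is $O(|k|)$ on $(-1,1]$. So there is a constant $L$ with
$$
|\psi(0)|\le L\rho,\qquad|\psi(k)-\psi(0)|\le L\rho|k| .
$$
Define $k_*=\psi(0)-2L^2\rho^2$, a function of $\omega$ alone. Eventually $|k_*|\le2L\rho\le\frac12$, and $k+L\rho|k|$ is increasing in $k$. Every $k\le k_*$ then satisfies $k+L\rho|k|\le\psi(0)$, and hence $k\le\psi(k)$. Thus the coverage is at least $E\,G(k_*)$, where $G$ is the distribution function of $k$ and $G(0)=1-\alpha$.

With $\Theta=1-u+u\omega^2$,
$$
k_*=\frac{2a\omega}{\lambda\Theta}+\frac{a\eta}{\lambda^2\Theta}+O\Big\{\rho\Big(\frac{|\omega|}{\lambda}+\frac1{\lambda^2}\Big)\Big\}.
$$
The first term is odd in $\omega$, and the last has $L^2$ norm $o(d^{-1/2}\lambda^{-2})$. Consequently,
$$
Ek_*=\frac{\eta\{1+o(1)\}}{(1-u)\lambda^2},\qquad Ek_*^2=\frac{4+o(1)}{(1-u)^2d\lambda^2}. \tag{A.13}
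$$

The density $g=G'$ is proportional to $(1+k)^{d/2-1}e^{-\tau k/2}$ under $(A_1)$, and to $(1+k)^{d/2-1}(1+uk)^{-(d+\nu)/2}$ under $(A_2)$. In both cases,
$$
(\log g)'(0)=-\tfrac12(1-u)(\tau-d)+O(1),\qquad(\log g)''=O(d)\ \text{ on }[-\tfrac12,\tfrac12].
$$
It follows that $|g''(k)|\le L'd\,g(0)e^{L'dk^2}$ on this interval, for a constant $L'$.

Now $dk_*^2=O\{(1+d\omega^2)/\lambda^2\}$, and $Ee^{d\omega^2/4}$ is bounded. The expected third order Taylor remainder of $G(k_*)$ is therefore $O\{g(0)d^{-1/2}\lambda^{-3}\}$. Together with (A.13), this gives
$$
E\,G(k_*)-G(0)=\frac{g(0)}{(1-u)\lambda^2}\Big\{\eta-\frac{\tau-d}{d}+o(d^{-1/2})\Big\}
=\frac{g(0)\{\varepsilon+o(1)\}}{(1-u)\lambda^2\sqrt d}.
$$
The right side is eventually positive, which is again a contradiction. Averaging over $\lambda$ proves the theorem. ∎

**Proof of Corollary 3.1.** For large $d$ we have $\tau>d$. Since $-M\log M\le1-M$, it follows that $R_{CH}<\tau$.

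Put $w=\tau-d+\sqrt d<\tau$ and $M_0=1-(d-2)/\tau$. Then $M=\max(\gamma,M_0)$, and so
$$
R_1\le\gamma\tau+(1-\gamma)w\le M\tau+(1-M)w .
$$
The function $-M\log M/(1-M)$ is increasing on $(0,1)$. Hence
$$
R_{CH}\ge M\tau+(1-M)\,dM_0\log(1/M_0).
$$
By (A.10), $dM_0\log(1/M_0)\asymp\sqrt d\log d$, whereas $w=O(\sqrt d)$. For large $d$, therefore, $R_{CH}\ge R_1$ for every sample. The two balls have the same centre, so Theorem 3.3 applies. ∎

**Proof of Theorem 3.4.** We use a likelihood ratio converse of the kind familiar in information theory [Verdú and Han (1994)]. Take $\Sigma=I$, and let $\mathcal C$ be any region with property (ii). Write
$$
\mathcal N=\{x:n_1d\le|x|^2\le n_2d\},\qquad v(x)=v_dR_{-\varepsilon}(x)^{d/2},
$$
where $v_d$ is the volume of the unit ball. For large $d$, $R_{-\varepsilon}$ is positive on $\mathcal N$.

Choose $n_1-1<t_1<t_2<n_2-1$. Draw $\theta_0$ from the density $\pi$ proportional to $|\theta|^{-d}$ on $\{t_1d\le|\theta|^2\le t_2d\}$. The law of $t=|\theta_0|^2/d$ does not depend on $d$, and $P(X\in\mathcal N)\to1$. Let $f$ be the probability density proportional to $|x|^{-d}$ on $\mathcal N$, and let $\phi$ be the $N_d(0,I)$ density. For $X\in\mathcal N$, put
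$$
U=2\log\frac{\pi(\theta_0)\,\phi(X-\theta_0)\,v(X)}{f(X)}.
$$
By (ii),
$$
P\{\theta_0\in\mathcal C(X),\ X\in\mathcal N,\ U\le-2\log d\}\le\frac1d\int_{\mathcal N}\frac{f(x)}{v(x)}\operatorname{vol}\mathcal C(x)\,dx\le\frac1d. \tag{A.14}
$$

The ratio of the normalizing constants of $\pi$ and $f$ does not depend on $d$. With $l$ and $\xi$ as in the proof of Theorem 3.3, Stirling's formula gives
$$
U=d\log\frac{|X|^2R_{-\varepsilon}}{td^2}+d-l+O(\log d).
$$
Given $t$, we have $|X|^2=td+2\xi+l$. By (3.7) and (A.10),
$$
\frac{|X|^2R_{-\varepsilon}}d=td+2\xi+(l-d)+c_\alpha\sqrt{2d(1+t^2)}-\varepsilon\sqrt d+o_p(\sqrt d).
$$
Expanding the logarithm yields
$$
tU=2\xi+(1-t)(l-d)+c_\alpha\sqrt{2d(1+t^2)}-\varepsilon\sqrt d+o_p(\sqrt d).
$$
The sum of the first two terms, divided by $\sqrt d$, is asymptotically centred normal with variance $4t+2(1-t)^2=2(1+t^2)$.

By (A.14) and dominated convergence, the coverage of $\mathcal C$ averaged over $\pi$ is at most
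$$
E\,\Phi\Big(c_\alpha-\frac{\varepsilon}{\sqrt{2(1+t^2)}}\Big)+o(1),
$$
where the $o(1)$ does not depend on $\mathcal C$. This is less than $1-\alpha$ for large $d$, so property (i) fails. ∎
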